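# Covariance-Aware Private Estimation with Heavy Tails in Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give polynomial-time $(\varepsilon,\delta)$-differentially private algorithms that estimate the mean of a heavy-tailed distribution in the Mahalanobis norm of its unknown covariance. If the distribution is $d$-dimensional and has $k>2$ bounded moments relative to its covariance, then

$$n=O\left(\frac d{\alpha^2}+\frac{d\log(d/\delta)}{\alpha^{k/(k-1)}\,\varepsilon}\right)$$

samples suffice for error $\alpha$, with no prior bound on the mean or covariance. This is optimal up to logarithmic factors. To our knowledge, the rate was previously attained only in exponential time, and polynomial-time estimators needed $d^{1+\Omega(1)}$ samples. We also treat distributions with only finite variance, and linear and logistic regression with heavy-tailed covariates. The main tool is an iterated ellipsoidal clipping procedure. It may clip a constant fraction of the data, yet one added point changes its weights by only a constant in total.

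## 1 Introduction

Given independent samples from a distribution on $\mathbb R^d$ with mean $\mu$ and covariance $\Sigma$, *covariance-aware* mean estimation asks for $\hat\mu$ with

$$\|\Sigma^{-1/2}(\hat\mu-\mu)\|\le\alpha .$$

Every linear functional of the mean is then accurate relative to its own standard deviation. Without privacy, the sample mean achieves this with $O(d/\alpha^2)$ samples whenever $\Sigma$ exists.

Under differential privacy (DP), the noise must be shaped like $\Sigma$, which is unknown. Publishing even a constant-factor approximation of $\Sigma$ takes $\tilde\Omega(d^{3/2})$ samples [Nar23]. Brown et al. [BGS+21] showed that this step can be skipped for sub-Gaussian data, and Liu, Kong, and Oh [LKO22] extended the conclusion to bounded moments. Their estimators take exponential time. Polynomial-time estimators followed [BHS23, KDH23], but their sample size is linear in $d$ only for light tails.

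This paper answers the question left between these two lines of work: can an efficient private algorithm attain the optimal covariance-aware rate for heavy-tailed data?

### 1.1 Results and Techniques

Call a distribution *$(k,b)$-hypercontractive* if its covariance $\Sigma$ is invertible and, for all $v$,

$$\mathbb E|\langle v,X-\mu\rangle|^k\le b^k(v^\top\Sigma v)^{k/2}.$$

We treat $k$ and $b$ as known constants. All the algorithms below are private on every input and succeed with probability at least $0.9$.

**Theorem 1.1** (Informal, see Theorem 4.1). *For every $k>2$, a polynomial-time $(\varepsilon,\delta)$-DP algorithm estimates the mean of any $(k,b)$-hypercontractive distribution to Mahalanobis error $\alpha$ from*

$$n=O\left(\frac d{\alpha^2}+\frac{d\log(d/\delta)}{\alpha^{k/(k-1)}\varepsilon}\right)$$

*samples.*

Both terms are necessary up to logarithmic factors (Corollary 6.2). So an unknown covariance costs at most logarithmic factors, even for efficient algorithms.

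The case $k=2$ contains every distribution with invertible covariance. Here we use a crude range bound, which enters logarithmically.

**Theorem 1.2** (Informal, see Theorem 4.2). *Suppose only that $\|\mu\|\le R$ and $R^{-2}I\preceq\Sigma\preceq R^2I$. A polynomial-time $(\varepsilon,\delta)$-DP algorithm achieves Mahalanobis error $\alpha$ from*

$$n=\tilde O\left(\frac{d\log R}{\alpha^2\varepsilon}\right)$$

*samples.*

Apart from logarithms, this is the rate for the easier problem in which $\Sigma\preceq I$ is promised and error is Euclidean [KSU20]. We know of no earlier estimator with this guarantee, efficient or not.

The same tool applies to regression. There $\Sigma=\mathbb E\,xx^\top$, and the error is $\|\Sigma^{1/2}(\hat\beta-\beta^*)\|$.

**Theorem 1.3** (Informal, see Corollaries 5.3 and 5.4). *Let the covariates have $k>2$ bounded moments relative to an arbitrary unknown $\Sigma\succ0$. Polynomial-time $(\varepsilon,\delta)$-DP algorithms achieve error $\alpha$*

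- *for linear regression with conditionally centered noise whose $q$-th moment is at most $1$, where $q\ge2$, from $O\big(\frac d{\alpha^2}+\frac{d\log(d/\delta)}{\alpha^{q/(q-1)}\varepsilon}\big)$ samples;*
- *for logistic regression with $\|\Sigma^{1/2}\beta^*\|=O(1)$, from $O\big(\frac d{\alpha^2}+\frac{d\log(d/\delta)}{\alpha\varepsilon}\big)$ samples.*

We do not determine the optimal logarithmic factors, including the dependence on $R$, and we prove no new lower bounds for regression.

### 1.2 Technical Overview

The starting point is the analysis of clipping by Agarwal, Kamath, Majid, Mouzakis, Silver, and Ullman [AKM+24, Theorem 4.2 and Section 4.2]. They measure the effect of clipping to a ball one direction at a time, rather than through the norms of the clipped points. This gives the sharp bias bound. It also shows that an error in the ball's center is damped, so feeding each estimate back as the next center is a contraction. They call this *threading*.

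In their setting the shape of the ball is known. We thread the shape too. We down-weight the points outside the current ellipsoid, recompute the ellipsoid from the weighted points, and repeat. Appending a coordinate equal to $1$ makes the center part of the shape.

**Technical Challenge 1: Many Points Are Clipped.** The estimators of [BHS23, KDH23] are stable when their ellipsoid contains all but about $\log(1/\delta)/\varepsilon$ points. Under a $k$-th moment bound, that can require radius about $\sqrt d\,n^{1/k}$. Privacy needs $n$ to exceed the squared radius, giving $n\gtrsim d^{k/(k-2)}$. This is $d^2$ for $k=4$, and no finite bound for $k=2$. The optimal radius is $\sqrt d\,\alpha^{-1/(k-1)}$, which may exclude a constant fraction of the sample.

**Technical Challenge 2: The Rounds Must Stay Hidden.** We cannot publish the intermediate ellipsoids, so we need the fixed point itself to be stable. One new point enlarges the ellipsoid, which raises the weights of clipped points, which enlarges the ellipsoid again. We show that, in trace norm, the gain of this loop is controlled by the largest *directional* second moment of the clipped points. Their number does not enter. When that moment is a small fraction of the total, the weights change by at most $4$ in $\ell_1$ (Theorem 3.4).

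**Technical Challenge 3: Guaranteeing the Contraction.** Privacy must hold for all inputs. For $k>2$, we test the directional condition privately by comparing the covariances retained at two radii. For $k=2$, the condition can fail on typical data. We then let the weights decay slightly more slowly than the inverse squared distance, which forces a contraction on every input (Theorem 3.5).

### 1.3 Related Work

Private heavy-tailed mean estimation with a known scale is studied in [KSU20, HKM22], and under person-level privacy in [AKM+24, Low26]. Private preconditioning [KLSU19] handles an unknown covariance by publishing it, and so faces the $d^{3/2}$ lower bound. Kothari, Manurangsi, and Velingker [KMV22] give efficient estimators under sum-of-squares certifiable moment bounds, with a larger polynomial sample size. For least squares, [BHH+24] obtain linear sample size when all leverage scores and residuals are bounded. The estimator of [ABMT25] assumes Gaussian covariates and uses about $d^2$ samples.

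The closest work is that of Brown, Hopkins, and Smith [BHS23]. From it we take the largest subset of low leverage, also studied in [DV04], and the ladder of thresholds that gives a low-sensitivity test. Shaping noise by an unpublished covariance comes from [BGS+21], and propose-test-release from [DL09]. Our fixed points are scatter M-estimators in the sense of Maronna [Mar76]. The iteration in Section 3.3 is a variant of the Lewis weight iteration [CP15]. The new ingredients are the two stability theorems, which place no limit on the number of clipped points, and the test that certifies the first of them.

## 2 Preliminaries

Throughout, $\alpha,\varepsilon\in(0,1]$, $\delta\in(0,1/2]$, and $t=\ln(2/\delta)$. The letters $C$ and $c$ denote sufficiently large and small constants, which may depend on $k$ and $b$. As usual, running times assume exact arithmetic and exact sampling of noise.

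For $A\succeq0$, write $\|v\|_A^2=v^\top Av$. Let $\|z\|^2_{A^{-1}}$ be the least $\theta\in[0,\infty]$ with $zz^\top\preceq\theta A$. It equals $z^\top A^{-1}z$ when $A\succ0$, and it is nonincreasing in $A$.

### 2.1 Privacy Preliminaries

**Definition 2.1.** Write $P\approx_{\varepsilon,\delta}Q$ if $P(T)\le e^\varepsilon Q(T)+\delta$ and $Q(T)\le e^\varepsilon P(T)+\delta$ for all events $T$. An algorithm is *$(\varepsilon,\delta)$-DP* if its output laws satisfy this relation on any two datasets of size $n$ that differ in one entry.

Our algorithms take $n$ as a public parameter and accept any dataset of size at most $n$. Two datasets are *adjacent* if one is the other with one point added. A replacement is a removal followed by an addition, so it suffices to prove $\approx_{\varepsilon/2,\delta/3}$ for adjacent datasets.

**Lemma 2.2** (Nearby Gaussians; cf. [BGS+21]). *Let $A,A'\succ0$. If*

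$$\|A^{-1/2}A'A^{-1/2}-I\|_F\le c\varepsilon/t\qquad\text{and}\qquad\|m-m'\|_{A^{-1}}\le c\varepsilon/\sqrt t,$$

*then $N(m,A)\approx_{\varepsilon/4,\delta/6}N(m',A')$.*

*Proof.* Put $H=A^{1/2}A'^{-1}A^{1/2}$ and $u=A^{-1/2}(m-m')$. At the point $m+A^{1/2}g$, the log-likelihood ratio is

$$\tfrac12\big(g^\top(H-I)g-\ln\det H\big)+u^\top Hg+\tfrac12u^\top Hu .$$

For standard Gaussian $g$, its mean is $O(\|H-I\|_F^2+\|u\|^2)$. By the Hanson–Wright inequality and the Gaussian tail bound, it exceeds its mean by at most $O(\|H-I\|_F\,t+\|u\|\sqrt t)$, except with probability $\delta/6$. The total is at most $\varepsilon/4$. The hypotheses are symmetric up to a factor of $2$, which gives the other direction. ∎

Set $\ell_*=\lceil50t/\varepsilon\rceil$.

**Lemma 2.3** (Propose-test-release [DL09]). *Give each dataset $S$ a score in $\{0,\dots,\ell_*\}$ and a distribution $Q_S$. Suppose adjacent datasets have scores differing by at most $1$, and satisfy $Q_S\approx_{\varepsilon/4,\delta/6}Q_{S'}$ when both scores are positive. Output a sample from $Q_S$ if*

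$$\mathrm{score}(S)+\mathrm{Lap}(4/\varepsilon)>\ell_*/2,$$

*and output $\bot$ otherwise. This is $(\varepsilon,\delta)$-DP. If the score is $\ell_*$, the test passes with probability at least $0.99$.*

*Proof.* The test is $\varepsilon/4$-private for adjacent datasets. If both scores are positive, apply composition. Otherwise both are at most $1$, and the test passes with probability at most $\delta/6$. The last claim is the Laplace tail bound. ∎

### 2.2 Bounded Moments

**Definition 2.4.** For $k\ge2$, a random vector $z\in\mathbb R^p$ is *$(k,b)$-isotropic* if $\mathbb E\,zz^\top=I$ and $\mathbb E|\langle v,z\rangle|^k\le b^k$ for all unit $v$.

Minkowski's inequality then gives $\mathbb E\|z\|^k\le(b\sqrt p)^k$.

**Fact 2.5** (Matrix Chernoff [Tro15, Section 5.1]). *Let $W$ be a sum of independent positive semidefinite $p\times p$ matrices of norm at most $r$, with $\|\mathbb EW\|\le m$. Then $\mathbb E\|W\|\le2m+r\ln p$, and for $\eta\in[0,1]$,*

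$$\mathbb P[\|W\|\ge(1+\eta)m]\le p\,e^{-\eta^2m/(3r)}.$$

## 3 Threaded Clipping in an Unknown Geometry

In this section we define the weights, prove that they are stable, and bound the bias they introduce. A parameter $\lambda>0$ fixes the clipping radius $\rho=\sqrt{\lambda n}$.

### 3.1 Threaded Weights

Fix points $z_i\in\mathbb R^p$, a *floor* $B\succeq0$, and a nonincreasing *profile* $\psi:[0,\infty]\to[0,1]$. For weights $w_i\in[0,1]$, define

$$A(w)=B+\sum_iw_iz_iz_i^\top,\qquad s_i(w)=\|z_i\|^2_{A(w)^{-1}} .$$

We call $s_i(w)$ the *leverage* of $z_i$.

> **Algorithm 1: Threaded Weights**
>
> 1. Set $w_i=1$ for all $i$.
> 2. Replace every $w_i$ by $\psi(s_i(w))$, and repeat until nothing changes.
> 3. Return $w$ and $A=A(w)$.

The weights do not change if an invertible linear map is applied to the points and, by congruence, to $B$.

**Lemma 3.1** (Monotonicity). *If $\psi$ takes at most $N$ values on the leverages that occur, Algorithm 1 stops within $nN$ rounds. Its output dominates every $\tilde w$ satisfying $\tilde w_i\le\psi(s_i(\tilde w))$ for all $i$. In particular, adding a point never decreases a weight.*

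*Proof.* The update is order preserving and starts from the largest weight vector. So the iterates decrease, and by induction they stay above $\tilde w$. For the last claim, take $\tilde w$ to be the old weights, with weight $0$ on the new point. ∎

For adjacent $S\subset S'$, primes refer to $S'$, and the new point has weight $0$ in $S$. We have $A\preceq A'$. When $A\succ0$, define

$$\Delta=\operatorname{tr}(I-A'^{-1}A)=\sum_i(w_i'-w_i)s_i'=\operatorname{tr}\big((A^{-1}-A'^{-1})A\big).\tag{1}$$

The eigenvalues of $A'^{-1/2}AA'^{-1/2}$ are at most $1$, and their deficits sum to $\Delta$. So if $\Delta\le1/2$, this matrix and its inverse are within $2\Delta$ of $I$ in Frobenius norm.

### 3.2 The Ramp Profile

Here $B=0$ and $\lambda\ell_*\le1/600$. The *ramp profile* is

$$\psi(s)=\min\{1,\max\{0,\,2-s/\lambda\}\},$$

rounded down to a multiple of $1/n$.

The test uses the step profiles $\mathbf 1[s\le\theta]$. Let $G_\theta(S)$ be the set of points that such a profile retains, and put

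$$M_\theta(S)=\sum_{i\in G_\theta(S)}z_iz_i^\top .$$

By Lemma 3.1, $G_\theta(S)$ is the largest subset whose points all have leverage at most $\theta$ within that subset. It grows with $\theta$ and with $S$. The ramp weights satisfy

$$w_i=1\ \text{ on }G_\lambda(S),\qquad w_i=0\ \text{ outside }G_{2\lambda}(S).\tag{2}$$

For the first claim, apply Lemma 3.1 to the indicator of $G_\lambda(S)$. For the second, note that every point in the support of $w$ has leverage at most $2\lambda$ within that support.

**Definition 3.2.** Let $\gamma=4\lambda$. For $0\le\ell\le\ell_*$, the dataset $S$ *passes level $\ell$* if

$$M_{\lambda e^{-\gamma\ell}}(S)\succ0\qquad\text{and}\qquad M_{2\lambda e^{\gamma\ell}}(S)\preceq\tfrac54e^{-2\gamma\ell}M_{\lambda e^{-\gamma\ell}}(S).$$

Its *score* is the largest level it passes, or $0$ if there is none.

Passing a level implies passing all lower levels.

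**Lemma 3.3.** *For adjacent $S,S'$ in either order and $\theta\le3\lambda$,*

$$M_\theta(S')\preceq e^\gamma M_{e^\gamma\theta}(S).\tag{3}$$

*Consequently, if $S$ passes level $\ell\ge1$, then $S'$ passes level $\ell-1$.*

*Proof.* If $S'\subset S$, then (3) is monotonicity. Otherwise, let $G$ be $G_\theta(S')$ with the new point removed if it is present. A point of $G_\theta(S')$ has leverage at most $\theta$, so

$$\sum_{i\in G}z_iz_i^\top\succeq(1-\theta)M_\theta(S')\succeq e^{-\gamma}M_\theta(S').$$

Each point of $G$ therefore has leverage at most $e^\gamma\theta$ within $G$. Hence $G\subseteq G_{e^\gamma\theta}(S)$, which proves (3). Applying (3) once in each order gives

$$M_{2\lambda e^{\gamma(\ell-1)}}(S')\preceq e^\gamma M_{2\lambda e^{\gamma\ell}}(S)\preceq\tfrac54e^{\gamma-2\gamma\ell}M_{\lambda e^{-\gamma\ell}}(S)\preceq\tfrac54e^{-2\gamma(\ell-1)}M_{\lambda e^{-\gamma(\ell-1)}}(S').$$

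The last inequality also shows that the last matrix is positive definite. ∎

**Theorem 3.4** (Stability of the ramp). *Let $S\subset S'$ be adjacent, and suppose at least one of them passes level $1$. Then $A\succ0$ and*

$$\Delta\le8\lambda,\qquad\|w'-w\|_1\le4 .$$

*Every point with $w'_i>0$ has squared norm at most $3\lambda$ in both $\|\cdot\|_{A^{-1}}$ and $\|\cdot\|_{A'^{-1}}$.*

*Proof.* We first show that

$$M_\lambda(S)\succ0\qquad\text{and}\qquad M_{2\lambda}(S')\preceq\tfrac54M_\lambda(S).$$

If $S$ passes level $1$, this follows from $M_{2\lambda}(S')\preceq e^\gamma M_{2\lambda e^\gamma}(S)$. If $S'$ does, it follows from $M_{\lambda e^{-\gamma}}(S')\preceq e^\gamma M_\lambda(S)$. By (2), $A\succeq M_\lambda(S)$.

Let $J$ be the set of points of $S$ whose weight increases. By (2), $J\subseteq G_{2\lambda}(S')\setminus G_\lambda(S)$. Since $G_\lambda(S)\subseteq G_{2\lambda}(S')$, we obtain the directional bound

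$$\sum_{i\in J}z_iz_i^\top\preceq M_{2\lambda}(S')-M_\lambda(S)\preceq\tfrac14A.\tag{4}$$

Put $\Gamma=\sum_{i\in J}(w'_i-w_i)$. Before rounding, the ramp is $1/\lambda$-Lipschitz. Using $A^{-1}-A'^{-1}\succeq0$, (4), and (1),

$$\Gamma\le1+\frac1\lambda\sum_{i\in J}z_i^\top(A^{-1}-A'^{-1})z_i\le1+\frac\Delta{4\lambda}.$$

Every point with $w_i'>0$, including possibly the new one, has $s_i'\le2\lambda$. So (1) also gives

$$\Delta\le2\lambda(1+\Gamma)\le4\lambda+\Delta/2 .$$

Thus $\Delta\le8\lambda$ and $\Gamma\le3$, and the new point adds at most $1$ to $\|w'-w\|_1$. The last claim follows from $A\succeq(1-8\lambda)A'$. ∎

### 3.3 The Power Profile

Now let $B\succ0$ and $\nu\in(0,1)$, and suppose every point satisfies $\|z_i\|^2_{B^{-1}}\le\lambda e^{1/\nu}$. The *power profile* is

$$\psi(s)=\min\{1,(\lambda/s)^{1-\nu}\},$$

rounded down to an integer power of $1+1/n$. Only $O(n/\nu)$ values occur. Since $s_i\le\lambda e^{1/\nu}$, the output satisfies $w_is_i\le3\lambda$.

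**Theorem 3.5** (Stability of the power profile). *If $p/n\le\lambda\le\nu/10$, then all adjacent $S\subset S'$ satisfy*

$$\Delta\le\frac{4\lambda}\nu,\qquad\sum_i(w'_i-w_i)\sqrt{s_i'}\le\frac{7\sqrt\lambda}\nu .$$

*Proof.* For a point of $S$ we have $s_i'\le s_i$ and $w_i'\le(1+\frac1n)\,w_i(s_i/s_i')^{1-\nu}$. The inequality $s_i^{1-\nu}(s_i')^{\nu}\le(1-\nu)s_i+\nu s_i'$ then yields

$$(w_i'-w_i)s_i'\le(1-\nu)\,w_i(s_i-s_i')+\frac{w_i's_i'}n .$$

We sum this over $S$. By (1) and $\sum_iw_iz_iz_i^\top\preceq A$, we have $\sum_iw_i(s_i-s_i')\le\Delta$. Also $\sum_iw_i's_i'\le p$. The new point contributes at most $3\lambda$ to (1). Therefore

$$\Delta\le3\lambda+(1-\nu)\Delta+p/n,$$

which gives the first bound.

Now $\Delta\le0.4$, so $s_i'\ge0.6s_i$. A point of $S$ whose weight increases has $s_i>\lambda$, and hence $\sqrt{s_i'}\le1.3\,s_i'/\sqrt\lambda$. These points contribute at most $1.3\Delta/\sqrt\lambda$ to the second sum. The new point contributes at most $\sqrt{3\lambda}$. ∎

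### 3.4 Technical Lemmata: Bounding the Bias

Let $z_1,\dots,z_n$ be independent copies of a $(k,b)$-isotropic vector $z$. Assume $\rho\ge\sqrt p$ and $\lambda\le c/\ln(2p)$, so that $n\ge100$. Define

$$\bar w_i=\min\Big\{1,\frac{4\rho^2}{\|z_i\|^2}\Big\},\qquad K=\{i:\|z_i\|\le\rho/2\},\qquad\pi=\mathbb P\big[\|z\|>\rho/2\big]\le\Big(\frac{2b\sqrt p}\rho\Big)^k .$$

The first lemma rules out a distant cluster that keeps its own leverage small.

**Lemma 3.6.** *With probability at least $0.99$, we have $\sum_i\bar w_iz_iz_i^\top\preceq1.01\,nI$. On this event, if $B\preceq I$ and $w_is_i(w)\le3\lambda$ whenever $w_i>0$, then $w\le\bar w$ and $A(w)\preceq1.02\,nI$.*

*Proof.* The first claim is Fact 2.5 with $r=4\lambda n$ and $m=n$. Write $\|A(w)\|=un$. Then $s_i(w)\ge\|z_i\|^2/(un)$, so

$$w_i\le\min\{1,\,3u\rho^2/\|z_i\|^2\}\le\max\{1,3u/4\}\,\bar w_i .$$

If $u>4/3$, this gives $un\le1+0.76\,un$, which is false for $n\ge100$. So $w\le\bar w$, and the bound on $A(w)$ follows. ∎

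The next lemma is a standard small-ball argument; cf. [KM15].

**Lemma 3.7.** *Let $k>2$ and $n\ge Cp$. There is $\kappa=\kappa(k,b)>0$ such that, with probability at least $0.99$, every set $T$ of at most $\kappa n$ indices satisfies $\sum_{i\notin T}z_iz_i^\top\succeq0.97\,nI$.*

*Proof.* Choose $L$ with $b^kL^{2-k}\le0.01$, and let $\phi(u)=\min\{u^2,L^2\}$. For unit $v$, we have $\mathbb E\phi(\langle v,z\rangle)\ge0.99$. Since $\phi$ is $2L$-Lipschitz, symmetrization and contraction give

$$\mathbb E\sup_{\|v\|\le1}\Big(n\,\mathbb E\phi(\langle v,z\rangle)-\sum_i\phi(\langle v,z_i\rangle)\Big)\le4L\sqrt{np}.$$

By Markov's inequality, with probability at least $0.99$ we have $\sum_i\phi(\langle v,z_i\rangle)\ge0.98n$ for all unit $v$. Removing $T$ loses at most $L^2|T|$. Take $\kappa=0.01/L^2$. ∎

**Corollary 3.8.** *Let $k>2$, $\rho\ge C\sqrt p$, and $\lambda\ell_*\le1/600$. With probability at least $0.97$, the events of Lemmas 3.6 and 3.7 hold, and:*

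1. *$|K^c|\le100\pi n\le\kappa n/3$;*
2. *the score is $\ell_*$;*
3. *the ramp weights equal $1$ on $K$, satisfy $w\le\bar w$, and give $0.97\,nI\preceq A\preceq1.02\,nI$.*

*Proof.* Item 1 is Markov's inequality. By Lemma 3.7, each point of $K$ then has leverage at most $\lambda/3$ within $K$. So for $\theta\in[\lambda/3,3\lambda]$ we have $K\subseteq G_\theta$, and Lemma 3.6 gives

$$0.97\,nI\preceq M_\theta\preceq1.02\,nI .$$

Since $\gamma\ell_*\le1/150$, level $\ell_*$ is passed. Item 3 follows from (2) and Lemma 3.6. ∎

Finally we bound the bias direction by direction, as in [AKM+24]. The bound allows the weights to depend on the entire sample.

**Lemma 3.9** (Bias). *With probability at least $0.99$, every $0\le w\le\bar w$ satisfies, with $J=\{i:w_i<1\}$,*

$$\Big\|\frac1n\sum_iw_iz_i-\mathbb Ez\Big\|\le b\pi^{1-1/k}+10\sqrt{\frac pn}+\sqrt{\frac{|J|}n}\;\Big\|\frac1n\sum_{i\in J}\bar w_iz_iz_i^\top\Big\|^{1/2}.$$

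*Proof.* For unit $v$, Hölder's inequality gives $|\mathbb E(1-\bar w_1)\langle v,z_1\rangle|\le b\pi^{1-1/k}$. The average $\frac1n\sum_i\bar w_iz_i$ has total variance at most $p/n$, so Chebyshev's inequality gives the second term. Outside $J$ we have $w_i=\bar w_i=1$. On $J$, we use $(\bar w_i-w_i)^2\le\bar w_i$ and Cauchy–Schwarz:

$$\sum_{i\in J}(\bar w_i-w_i)\langle v,z_i\rangle\le|J|^{1/2}\Big(\sum_{i\in J}\bar w_i\langle v,z_i\rangle^2\Big)^{1/2}.\qquad∎$$

## 4 Mean Estimation

Both mean estimators use the following template, with $p=d+1$.

> **Algorithm 2: Covariance-Aware Mean Estimator**
>
> 1. Form $z_i=(X_i,1)$ and run Algorithm 1.
> 2. Draw $Y\sim N\big(\sum_iw_iz_i,\ \sigma^2A\big)$.
> 3. Return $\hat\mu=(Y_1,\dots,Y_d)/Y_p$.

For the accuracy analysis, apply the linear map $(x,u)\mapsto(\Sigma^{-1/2}(x-u\mu),\,u)$. It preserves the weights and makes $z$ isotropic with mean $e_p$. It sends $Y$ to $Y_p\cdot(\Sigma^{-1/2}(\hat\mu-\mu),1)$. So it suffices to prove $\|Y/n-e_p\|\le\alpha/2$ in the new coordinates.

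When $A\preceq1.02\,nI$, the noise in $Y/n$ has norm at most $11\sigma\sqrt{p/n}$ with probability at least $0.99$. It is therefore enough to show

$$\Big\|\frac1n\sum_iw_iz_i-\mathbb Ez\Big\|\le\frac\alpha4\qquad\text{and}\qquad\sigma\sqrt{\frac pn}\le\frac\alpha{44}.\tag{5}$$

In each proof below we first fix the constants $C_0$ and $C_1$ sufficiently large, and then the constant $C$ in the sample size.

### 4.1 More than Two Moments

**Theorem 4.1.** *Fix $k>2$ and $b\ge1$, and let*

$$n\ge C\left(\frac d{\alpha^2}+\frac{d\ln(d/\delta)}{\alpha^{k/(k-1)}\varepsilon}\right).$$

*There is a polynomial-time $(\varepsilon,\delta)$-DP algorithm that, given $n$ samples from any $(k,b)$-hypercontractive distribution, outputs $\hat\mu$ with $\|\Sigma^{-1/2}(\hat\mu-\mu)\|\le\alpha$ with probability at least $0.9$.*

*Proof.* Run Algorithm 2 with the ramp profile and

$$\rho=C_1\sqrt p\,\alpha^{-1/(k-1)},\qquad\sigma=C_0\sqrt{\lambda t}/\varepsilon .$$

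Release the result through Lemma 2.3, using the score of Definition 3.2. The sample size ensures

$$\lambda\le\frac{c\,\varepsilon\,\alpha^{(k-2)/(k-1)}}{\ln(d/\delta)},\tag{6}$$

so the standing assumptions on $\lambda$ in Sections 3.2 and 3.4 hold. The algorithm makes $2\ell_*+3\le n$ calls to Algorithm 1, each with $O(n^2)$ rounds.

**Analysis of privacy.** By Lemma 3.3, the score has sensitivity $1$. If two adjacent datasets have positive scores, Theorem 3.4 gives $\Delta\le8\lambda$ and

$$\Big\|\sum_i(w_i'-w_i)z_i\Big\|_{A'^{-1}}\le4\sqrt{3\lambda}.$$

By (6) and the choice of $\sigma$, Lemma 2.2 applies to the two laws of $Y$. Lemma 2.3 then gives privacy.

**Analysis of accuracy.** In the new coordinates $z$ is $(k,2b)$-isotropic, so

$$\pi\le(4b/C_1)^k\,\alpha^{k/(k-1)}.$$

Assume the event of Corollary 3.8. The score is $\ell_*$, and the set $J$ of Lemma 3.9 lies in $K^c$, so $|J|\le100\pi n$. Hölder's inequality gives

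$$\mathbb E\,\langle v,z\rangle^2\,\mathbf 1[\|z\|>\rho/2]\le4b^2\pi^{1-2/k}$$

for unit $v$. By Fact 2.5 and Markov's inequality, with probability at least $0.99$,

$$\Big\|\frac1n\sum_{i\notin K}\bar w_iz_iz_i^\top\Big\|=O\big(b^2\pi^{1-2/k}+\lambda\ln p\big).$$

Lemma 3.9 therefore bounds the first quantity in (5) by

$$O\big(b\pi^{1-1/k}+\sqrt{p/n}+\sqrt{\pi\lambda\ln p}\big).$$

By (6) and the choice of $C_1$ and $C$, each term is an arbitrarily small multiple of $\alpha$. Finally,

$$\sigma\sqrt{\frac pn}=\frac{C_0C_1\,p\sqrt t}{\alpha^{1/(k-1)}\varepsilon n}\le\frac\alpha{44}.$$

The failure probabilities sum to less than $0.1$. ∎

### 4.2 Finite Variance

**Theorem 4.2.** *Let $R\ge2$ and*

$$n\ge\frac{C\,d\ln(nR)\ln(d/\delta)}{\alpha^2\varepsilon}.$$

*There is a polynomial-time $(\varepsilon,\delta)$-DP algorithm that, given $n$ samples from any distribution with $\|\mu\|\le R$ and $R^{-2}I\preceq\Sigma\preceq R^2I$, outputs $\hat\mu$ with $\|\Sigma^{-1/2}(\hat\mu-\mu)\|\le\alpha$ with probability at least $0.9$.*

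*Proof.* Discard every $z_i$ with $\|z_i\|^2>200npR^2$. Run Algorithm 2 with the power profile and

$$B=\frac I{3R^4},\qquad\rho=\frac{C_1\sqrt p}\alpha,\qquad\nu=\frac1{\ln(600n^2R^6)},\qquad\sigma=\frac{C_0\sqrt{\lambda t}}{\nu\varepsilon}.$$

Since $\lambda\ge p/n$, the remaining points satisfy $\|z_i\|^2_{B^{-1}}\le\lambda e^{1/\nu}$. The sample size ensures $\lambda/\nu\le c\varepsilon/\ln(d/\delta)$. Algorithm 1 stops within $O(n^2/\nu)$ rounds.

**Analysis of privacy.** After the discarding step, adjacent datasets are adjacent or equal. Theorem 3.5 verifies both hypotheses of Lemma 2.2 on every input, so no test is needed.

**Analysis of accuracy.** Since $\mathbb E\|z\|^2\le2pR^2$, nothing is discarded with probability at least $0.99$. For all $(v,u)\in\mathbb R^d\times\mathbb R$,

$$\|v\|^2+u^2\le3R^2\|v\|^2+2(\langle v,\mu\rangle+u)^2\le3R^4\,\mathbb E\langle(v,u),z\rangle^2 .$$

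Hence $B\preceq\mathbb E\,zz^\top$. In the new coordinates, $B\preceq I$ and $z$ is $(2,1)$-isotropic. Lemma 3.6 gives $w\le\bar w$ and $A\preceq1.02\,nI$.

A point with $w_i<1$ has $s_i>\lambda$, and so $w_is_i\ge\lambda/2$. Since $\sum_iw_is_i\le p$, it follows that $|J|/n\le2p/\rho^2$. Lemma 3.9, with its last norm bounded by Lemma 3.6, bounds the first quantity in (5) by

$$O\big(\sqrt p/\rho+\sqrt{p/n}\big)\le\alpha/4 .$$

Also $\sigma\sqrt{p/n}=C_0C_1p\sqrt t/(\alpha\nu\varepsilon n)\le\alpha/44$. The failure probabilities sum to less than $0.1$. ∎

## 5 Regression

In this section we weight the covariates with the ramp profile and then minimize a weighted convex loss. Let $h(y,u)$ be convex and differentiable in $u$, with derivative $h'$. We assume, for some $\tau\ge1$, $a\in(0,1]$, and function $m$, that:

- $|h'(y,u)|\le\tau$ everywhere;
- $h(y,\cdot)$ is $a$-strongly convex on the interval $|u-m(y)|\le\tau$.

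Set

$$\rho=C_1\sqrt d,\qquad\eta=\frac{40\lambda}a,\qquad\sigma=\frac{C_0\,\tau\sqrt{\lambda t}}{a\varepsilon}.$$

> **Algorithm 3: Covariance-Aware Regression**
>
> 1. Run Algorithm 1 on $z_i=x_i$ with the ramp profile. If $A$ is singular, set the score to $0$ and go to Step 4.
> 2. Let $F(\beta)=\sum_iw_i\,h(y_i,\langle x_i,\beta\rangle)$. With a fixed deterministic solver, find $\tilde\beta$ such that $\|\nabla F(\tilde\beta)\|_{A^{-1}}\le\tau\sqrt\lambda$. Put $r_i=\langle x_i,\tilde\beta\rangle-m(y_i)$.
> 3. Let the score be the largest $\ell\in\{1,\dots,\ell_*\}$ such that the covariates pass level $\ell$ and
> $$\sum_{i:\,|r_i|\le(1-\eta\ell)\tau}w_ix_ix_i^\top\succeq\big(\tfrac12+\eta\ell\big)A.\tag{7}$$
> If there is no such $\ell$, the score is $0$.
> 4. Use Lemma 2.3 to release $\hat\beta\sim N(\tilde\beta,\sigma^2A^{-1})$, replacing this law by a fixed one when the score is $0$.

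**Theorem 5.1.** *Fix $k>2$ and $b\ge1$. Let $\tau\ge C$ and*

$$n\ge C\left(\frac d{a^2\alpha^2}+\frac{\tau d\ln(d/\delta)}{a\alpha\varepsilon}\right).$$

*Then Algorithm 3 is $(\varepsilon,\delta)$-DP. Suppose further that the samples are i.i.d. and that $\Sigma^{-1/2}x$ is $(k,b)$-isotropic. Suppose also that for some $\beta^*$, writing $g=h'(y,\langle x,\beta^*\rangle)$, we have*

$$\mathbb P\big[|\langle x,\beta^*\rangle-m(y)|>\tau/2\big]\le\frac\kappa{300},\qquad|\mathbb E[g\mid x]|\le\frac{a\alpha}{10},\qquad\mathbb E[g^2\mid x]\le1 .$$

*Then $\|\hat\beta-\beta^*\|_\Sigma\le\alpha$ with probability at least $0.9$.*

The sample size ensures $\lambda\le c\,a\varepsilon/\ln(d/\delta)$. In particular, $\eta\ell_*\le1/10$ and $\lambda\ell_*\le1/600$. We first show that the solution and the score are stable.

**Lemma 5.2.** *Let $S$ have score $\ell\ge1$, and let $S'$ be adjacent to $S$ in either order. Then $\|\tilde\beta'-\tilde\beta\|_A\le20\tau\sqrt\lambda/a$, and $S'$ has score at least $\ell-1$.*

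*Proof.* By Theorem 3.4, $\|w-w'\|_1\le4$, and every point with positive weight in either dataset has $\|x_i\|^2_{A^{-1}}\le3\lambda$. Hence $A'\preceq(1+12\lambda)A$, and for all $\beta$,

$$\|\nabla F'(\beta)-\nabla F(\beta)\|_{A^{-1}}\le4\tau\sqrt{3\lambda}\le7\tau\sqrt\lambda .$$

Consider the ball of radius $20\tau\sqrt\lambda/a$ around $\tilde\beta$ in $\|\cdot\|_A$. Within it, the prediction at each positively weighted point moves by at most $35\tau\lambda/a\le\eta\tau$. By (7), $F$ is $(a/2)$-strongly convex in $\|\cdot\|_A$ on this ball.

Follow any ray from $\tilde\beta$ at unit speed in $\|\cdot\|_A$. At the boundary of the ball, the derivative of $F$ is at least $(10-1)\tau\sqrt\lambda$. The derivative of $F'$ is thus at least $2\tau\sqrt\lambda$ there and, by convexity, beyond. So outside the ball,

$$\|\nabla F'\|_{A'^{-1}}\ge\frac{2\tau\sqrt\lambda}{\sqrt{1+12\lambda}}>\tau\sqrt\lambda,$$

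and $\tilde\beta'$ lies inside it.

Each positively weighted point of $S'$ that is counted in (7) for $S$ now has $|r_i'|\le(1-\eta(\ell-1))\tau$. With the weights $w'$, these points have second moment at least

$$\big(\tfrac12+\eta\ell-12\lambda\big)A\succeq\big(\tfrac12+\eta(\ell-1)\big)A' .$$

The covariates of $S'$ pass level $\ell-1$ by Lemma 3.3. ∎

*Proof of Theorem 5.1.*

**Analysis of privacy.** By Lemma 5.2, the score has sensitivity $1$. For positive scores, Lemma 5.2 and the bound $\Delta\le8\lambda$ verify the hypotheses of Lemma 2.2. Apply Lemma 2.3.

**Analysis of accuracy.** The weights and the tolerance in Step 2 are invariant under linear changes of coordinates, so we may take $\Sigma=I$. Assume the event of Corollary 3.8. With probability at least $0.99$, at most $\kappa n/3$ points have $|\langle x_i,\beta^*\rangle-m(y_i)|>\tau/2$.

Take any $\beta$ with $\|\beta-\beta^*\|\le1$. The number of $i\in K$ with $|\langle x_i,\beta-\beta^*\rangle|>0.4\tau$ is at most $1.02n/(0.16\tau^2)\le\kappa n/3$. Remove these two sets and $K^c$. The remaining points have weight $1$, and their predictions stay within $0.9\tau$ of $m(y_i)$ on the segment from $\beta^*$ to $\beta$. By Lemma 3.7, their second moment is at least $0.97\,nI$. This has two consequences:

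- $F$ is $0.97an$-strongly convex along each such segment.
- If $\|\tilde\beta-\beta^*\|\le1$, then (7) holds at level $\ell_*$, so the score is $\ell_*$.

The weights depend only on the covariates. Conditional on the covariates, $\nabla F(\beta^*)=\sum_iw_ig_ix_i$ is a sum of independent vectors. By Cauchy–Schwarz in each direction, its mean has norm at most $1.01\,n\,a\alpha/10$. Its total variance is at most $\operatorname{tr}A\le1.02\,nd$. So $\|\nabla F(\beta^*)\|\le a\alpha n/4$ with probability at least $0.99$.

It follows that $\|\nabla F(\beta)\|\ge a\alpha n/5$ whenever $\|\beta-\beta^*\|\ge\alpha/2$. On the other hand, Step 2 guarantees

$$\|\nabla F(\tilde\beta)\|\le1.01\,\tau\rho<a\alpha n/5 .$$

Hence $\|\tilde\beta-\beta^*\|<\alpha/2$. With probability at least $0.99$, the added noise has norm at most $11\sigma\sqrt{d/n}\le\alpha/2$. The failure probabilities sum to less than $0.1$. ∎

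In the two corollaries, $\Sigma^{-1/2}x$ is $(k,b)$-isotropic with $k>2$.

**Corollary 5.3** (Linear regression). *Let $y=\langle x,\beta^*\rangle+\xi$, where $\mathbb E[\xi\mid x]=0$ and $\mathbb E[|\xi|^q\mid x]\le\varsigma^q$ for known $\varsigma>0$ and $q\ge2$. A polynomial-time $(\varepsilon,\delta)$-DP algorithm achieves $\|\hat\beta-\beta^*\|_\Sigma\le\alpha\varsigma$ with probability at least $0.9$ from*

$$O\left(\frac d{\alpha^2}+\frac{d\ln(d/\delta)}{\alpha^{q/(q-1)}\varepsilon}\right)$$

*samples.*

*Proof.* Rescale so that $\varsigma=1$. Use the Huber loss, for which $h'(y,u)$ is $u-y$ clipped to $[-\tau,\tau]$. Take $m(y)=y$, $a=1$, and $\tau=C\alpha^{-1/(q-1)}$. Then

$$|\mathbb E[g\mid x]|\le\tau^{1-q},\qquad\mathbb E[g^2\mid x]\le1,\qquad\mathbb P[|\xi|>\tau/2]\le4/\tau^2,$$

so Theorem 5.1 applies. Step 2 is a convex quadratic program, solvable in time polynomial in the input length. ∎

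**Corollary 5.4** (Logistic regression). *Let $y\in\{\pm1\}$ with $\mathbb P[y=1\mid x]=1/(1+e^{-\langle x,\beta^*\rangle})$, and let $\|\beta^*\|_\Sigma\le R_0$ for a known constant $R_0\ge1$. A polynomial-time $(\varepsilon,\delta)$-DP algorithm achieves $\|\hat\beta-\beta^*\|_\Sigma\le\alpha$ with probability at least $0.9$ from*

$$O_{R_0}\left(\frac d{\alpha^2}+\frac{d\ln(d/\delta)}{\alpha\varepsilon}\right)$$

*samples.*

*Proof.* Take $h(y,u)=\ln(1+e^{-yu})$, $m=0$, $\tau=CR_0$, and $a=e^{-\tau}/4$. Then $\mathbb E[g\mid x]=0$ and $|g|\le1$. Markov's inequality gives $\mathbb P[|\langle x,\beta^*\rangle|>\tau/2]\le4R_0^2/\tau^2$, so Theorem 5.1 applies. The function $F$ is nonnegative and $1$-smooth in $\|\cdot\|_A$, with $F(0)\le n$. Gradient descent preconditioned by $A$ therefore completes Step 2 in $O(n/\lambda)$ iterations. ∎

## 6 Lower Bound

We deduce the optimality of Theorem 4.1 from a known bound for Euclidean error.

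**Proposition 6.1** ([Nar23, Theorem 5.1], as restated in [AKM+24, Section 6]). *Fix $k\ge2$. There are constants $D_k$ and $C$ with the following property. Let $\alpha,\varepsilon\le1$, and let $\delta$ be at most $(\alpha\varepsilon/d)^C$, up to logarithmic factors. Suppose an $(\varepsilon,\delta)$-DP algorithm achieves $\|\hat\mu-\mu\|\le\alpha$ with probability at least $2/3$ on every distribution with $\mathbb E|\langle v,X-\mu\rangle|^k\le D_k$ for all unit $v$. Then*

$$n=\tilde\Omega\left(\frac d{\alpha^2}+\frac d{\alpha^{k/(k-1)}\varepsilon}\right).$$

**Corollary 6.2.** *For $k>2$, $b\ge D_k^{1/k}+\sqrt k$, $\alpha\le c$, and the same range of $\delta$, this lower bound also holds for Mahalanobis mean estimation over $(k,b)$-hypercontractive distributions.*

*Proof.* Take a distribution as in Proposition 6.1, and add an independent standard Gaussian to each sample. The mean is unchanged, and the new covariance satisfies

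$$I\preceq\Sigma\preceq(1+D_k^{2/k})I .$$

By Minkowski's inequality, the new distribution is $(k,b)$-hypercontractive. Mahalanobis error $\alpha$ for it implies Euclidean error $O(\alpha)$, and adding the noise preserves privacy. ∎
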